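\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Quantum Codes on Surfaces]{Bounding Local Quantum Codes on Surfaces of Arbitrary Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stabilizer code with local generators on an $n$-vertex tiling of a closed surface, with bounded local geometry, satisfies $kd^2=O(n\log^2 2k)$, where $k$ is its dimension and $d$ its distance. The constant does not depend on the genus. This is best possible, was known only for surface codes and color codes, and settles the two-dimensional case of a question of Breuckmann and Eberhardt. For codes on bounded-degree graphs that are planar, or exclude any fixed minor, we prove that $kd^2=O(n)$.
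\end{abstract}
\maketitle

\section{Introduction}

A stabilizer code of dimension $k$ and distance $d$ stores $k$ logical qubits in such a way that the loss of any $d-1$ physical qubits can be corrected. It is \emph{local} on a graph if its qubits sit on the vertices and each of its generators acts inside a ball of bounded radius. We study how the geometry of the graph limits $k$ and $d$.

Bravyi, Poulin and Terhal~\cite{BPT} proved that local codes on a square grid with $n$ vertices satisfy $kd^2=O(n)$. Negative curvature allows slightly more, since surface codes on closed hyperbolic surfaces can have $k=\Theta(n)$ and $d=\Theta(\log n)$~\cite{FML}. Following work of Fetaya~\cite{Fet}, Delfosse~\cite{Del} showed that surface codes and color codes satisfy $kd^2=O(n\log^2 2k)$ in every genus. His proof applies the systolic inequality of Gromov~\cite{Gro}, and relies on the fact that the logical operators of these codes come from cycles of the surface.

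Breuckmann and Eberhardt~\cite{BE} asked for bounds on general local codes in non-Euclidean lattices. In dimension two, the results above suggest the following precise form of their question.

\begin{quest}\label{q:main}
What is the best trade-off between $n$, $k$ and $d$ for local stabilizer codes on surfaces? Can such codes outperform hyperbolic surface codes?
\end{quest}

Baspin and Krishna~\cite{BK} obtained the first general bounds, using separators. They give $d=O(\sqrt{gn})$ in genus $g\ge1$. This says nothing about hyperbolic surfaces, where $g=\Theta(n)$ and the graph may be an expander. Even for planar graphs, the best bound was $kd^{3/2}=O(n)$, due to Baspin, Guruswami, Krishna and Li~\cite{BGKL}, who conjectured that the exponent can be raised to $2$. Lu, Fu and Liu~\cite{LFL} recently obtained the exponent $2$ under assumptions on the growth of balls, which exclude hyperbolic lattices.

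Our main theorem answers Question~\ref{q:main}. A \emph{$(\Delta,\rho)$-tiling} is a simple graph embedded in a closed connected surface, with every face a disc bounded by a cycle, such that
\begin{itemize}
\item all vertex degrees and face lengths are at most $\Delta$, and
\item the subgraph induced by any ball of radius $2\rho$ lies in a closed disc formed by at most $\Delta$ faces.
\end{itemize}
For a suitable $\Delta$, this covers all regular Euclidean or hyperbolic tilings of a given type whose non-contractible cycles are longer than a constant. A code is \emph{$\rho$-local} on a graph if each vertex carries at most $\rho$ qubits and each generator is supported in a ball of radius $\rho$.

\begin{thm}\label{thm:main}
For all positive integers $\Delta,\rho$ there is a constant $C$ such that every stabilizer code of dimension $k\ge1$ and distance $d$ that is $\rho$-local on an $n$-vertex $(\Delta,\rho)$-tiling $G$ satisfies
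\[
kd^2\le Cn\log^2 2k\qquad\text{and}\qquad d\le C\operatorname{diam}(G).
\]
\end{thm}

In particular, $d=O(\log n)$ whenever the rate $k/n$ is bounded away from zero or the tiling is an expander. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, with a very large constant $C$. In Section~\ref{sec:minor} we show that excluding a minor removes both the logarithm and the assumptions on faces. This gives the exponent conjectured in~\cite{BGKL} for these graphs.

\begin{thm}\label{thm:minor}
For every graph $J$ and all positive integers $\Delta,\rho$ there is a constant $C$ such that every stabilizer code of dimension $k\ge1$ and distance $d$ that is $\rho$-local on an $n$-vertex $J$-minor-free graph of maximum degree at most $\Delta$ satisfies $kd^2\le Cn$.
\end{thm}

Our starting point is an idea of Esperet and Joret~\cite{EJ}. They $3$-color planar graphs of bounded degree with bounded monochromatic components by working in layers, where two colors play unequal roles, one small and one large. For us, a small component is harmless because it has fewer than $d$ qubits, and a large one because it is enclosed by a short boundary. The logical qubits are then charged to the third color. This scheme proves Theorem~\ref{thm:minor} directly. In Theorem~\ref{thm:main} the third color consists of few balls rather than few vertices, and an algebraic argument is needed to exploit this.

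Section~\ref{sec:conc} discusses sharpness and open problems.

\section{Preliminaries}

Vector spaces are over $\F$ and logarithms are in base $2$. We write $B(v,r)$ for the ball of radius $r$ around a vertex $v$, and $N(U)$ for the set of vertices outside $U$ with a neighbor in $U$. Implicit constants depend only on the fixed parameters $\Delta,\rho,J$ and on the rank bound $\kappa$ introduced below.

Pauli operators, taken up to phase, form a vector space with two coordinates per qubit. It carries a symplectic form, with $[P,Q]=0$ exactly when $P$ and $Q$ commute. A \emph{stabilizer code} is given by a set $\calG$ of independent commuting \emph{generators}. A \emph{logical operator} is one that commutes with all generators, and it is \emph{trivial} if it lies in their span. On logical operators the form has rank $2k$, and its radical consists of the trivial ones. The distance $d$ is the least number of qubits in the support of a non-trivial logical operator.

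The \emph{connectivity graph} joins two qubits if some generator acts on both. A set of qubits is \emph{correctable} if it supports no non-trivial logical operator. Sets of size less than $d$ are thus correctable, as are subsets of correctable sets. We use the following standard facts~\cite{BT,BPT} (see also~\cite[Section 2]{BK} and~\cite[Section 2]{BGKL}), where adjacency refers to the connectivity graph.
\begin{enumerate}[(C1)]
\item On a correctable set, every logical operator agrees with a sum of generators.
\item A set whose components are all correctable is correctable.
\item If $U$ and $T\supseteq N(U)$ are correctable, then so is $U\cup T$.
\item If the qubits are partitioned into two correctable sets and a third set $Z$, then $k\le|Z|$.
\end{enumerate}

\section{Proof of the main theorem}\label{sec:main}

Here is an outline. We replace the code by a system of vector spaces of bounded dimension on the edges of the tiling, with a linear relation between any two consecutive edges. For a surface code, these relations may be taken to be isomorphisms. Every vector can then be moved along every path, so cycles can be routed through a sparse net of points, and a girth argument in the style of Gromov~\cite{Gro} finds a short non-trivial cycle.

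In general a vector may get stuck. The technical step, Lemma~\ref{lem:drain}, removes the obstructions one dimension at a time, losing a constant factor in the distance each time. A sparse net exists only where balls have quadratic volume. We handle the rest of the surface with a small and a large color (Lemmas~\ref{lem:ball} and~\ref{lem:color}). The translation from codes to systems comes last.

\smallskip

We use the combinatorial description of embedded graphs. A \emph{map} $M$ has a finite set of \emph{edges}. Each edge has two \emph{ends}, two \emph{sides}, and four \emph{flags}, one for each choice of an end and a side. The flags of $M$ are partitioned into pairs called \emph{corners}. Passing alternately to the other flag of the same corner and to the other flag of the same end splits the flags into cycles, the \emph{vertices} of $M$. Using sides instead of ends gives the \emph{faces}. The \emph{dual map} $M^*$ is obtained by exchanging ends and sides.

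The \emph{medial graph} $\Gamma$ is the multigraph whose \emph{nodes} are the edges of $M$, in which each corner joins the nodes containing its two flags. It is the same for $M$ and $M^*$.

A \emph{system} $R$ on $M$ assigns a vector space $F_e$ to each node $e$, and a subspace $R_c\subseteq F_e\oplus F_{e'}$ to each corner $c$ joining $e$ and $e'$. We call $\dim F_e$ the \emph{dimension} of $e$, and assume throughout that it is at most a fixed integer $\kappa\ge1$. The \emph{dual system} $R^*$ on $M^*$ consists of the dual spaces $F_e^*$ and the annihilators $R_c^\perp$.

A \emph{chain} $r$ chooses an element of each $R_c$, and so gives a value to each flag. Its \emph{support} is the set of corners where it is non-zero, and its \emph{size} is the number of these corners. Its \emph{boundary} at $e$ is the sum of its values on the four flags of $e$. The chain is \emph{closed} if its boundary vanishes everywhere. In that case its \emph{flux} $\bar r\in\bigoplus_e F_e$ is defined by letting $\bar r_e$ be the sum of the two values at either end of $e$.

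A \emph{ring} around a vertex is a chain supported on the corners of that vertex with equal values on the two flags of each end. Rings around faces are defined in the same way with sides. Rings are closed, and a sum of rings is called \emph{trivial}. Let $k(R)$ be the dimension of the space of closed chains modulo trivial ones. Let $D(R)$ be the least size of a non-trivial closed chain of $R$ or $R^*$, or $\infty$ if there is none.

\begin{lem}\label{lem:dual}
Let $R$ be a system on $M$.
\begin{enumerate}[(a)]
\item A vector $x\in\bigoplus_eF_e$ is the flux of a closed chain if and only if it is orthogonal to the flux of every ring of $R^*$ around a vertex of $M$. The chain may be taken to vanish at all vertices not incident with the support of $x$.
\item A closed chain of $R$ is trivial if and only if its flux is orthogonal to the flux of every closed chain of $R^*$.
\end{enumerate}
In particular, triviality depends only on the flux, and $k(R)=k(R^*)$.
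\end{lem}
\begin{proof}
For a vertex $v$, consider the map $\bigoplus_c R_c\to\bigoplus_h F_{e(h)}$, where $c$ ranges over the corners at $v$ and $h$ over the ends at $v$, that adds the two values at each end. Here $e(h)$ is the edge containing $h$. The vector $x$ is a flux exactly when $(x_{e(h)})_h$ lies in the image of this map for every $v$. The annihilator of the image consists of the families $(y_h)_h$ in which consecutive terms lie in the corresponding $R_c^\perp$. These are the rings of $R^*$ around $v$, and $\sum_h y_h(x_{e(h)})$ is the pairing of $x$ with the flux of the ring. This proves (a).

By (a) applied to $R^*$, the orthogonality condition in (b) holds for $r$ exactly when $\bar r$ is the flux of a sum of rings of $R$ around faces. Closed chains with zero flux are precisely the sums of rings around vertices, so (b) follows.
\end{proof}

A directed path in $\Gamma$ from $e$ to $e'$ is a \emph{drain} if, for each of its corners $c$, the space $R_c$ projects onto the space of the node preceding $c$. Choosing linear sections, we obtain a linear map $\theta_e$ from $F_e$ to chains supported on the drain, such that the boundary of $\theta_e(x)$ is the sum of $x$ at $e$ and some vector at $e'$.

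\begin{lem}\label{lem:drain}
Let $m\ge1$, and let $M$ be a map whose vertices and faces have at most $m$ corners each. Let $N$ be a set of nodes with $\dist_\Gamma(e,N)\le m$ for every node $e$. If $R$ is a system on $M$ with $D(R)>(7\kappa)^\kappa m$, then there is a system $R'$ on $M$ with $k(R')=k(R)$ and $D(R')>m$, in which every node $e$ of positive dimension has a drain to $N$ of length at most $2^\kappa(\dist_\Gamma(e,N)+1)$.
\end{lem}
\begin{proof}
Write $\delta(e)=\dist_\Gamma(e,N)+1$. We modify the system in rounds $j=\kappa,\dots,1$, without changing $k(R)$ or increasing any dimension. Before round $j$, the following will hold:
\begin{itemize}
\item $D(R)>(7\kappa)^jm$, and
\item each node $e$ of dimension $i>j$ has a drain to $N$ of length at most $(2^{\kappa-i+1}-1)\delta(e)$, all of whose nodes have dimension at least $i$.
\end{itemize}
This is true for $j=\kappa$, and for $j=0$ it gives the lemma. We describe round $j$, and put $\mu=(7\kappa)^{j-1}m$.

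A corner is \emph{invertible} if $R_c$ is the graph of an isomorphism. This holds for $R$ if and only if it holds for $R^*$. A \emph{root} is a node of dimension $j$ that lies in $N$ or is incident with a non-invertible corner. For a node $e$ of dimension $j$, let $w(e)$ be its distance to the nearest root. A path from $e$ uses only invertible corners and nodes of dimension $j$ until it meets a root. Hence $w(e)\le\dist_\Gamma(e,N)\le\mu$, and
\begin{equation}\label{eq:free}
\text{paths of length at most $w(e)$ from $e$ use only invertible corners.}
\end{equation}
Join each non-root node $e$ of dimension $j$ to a neighbor $e'$ with $w(e')=w(e)-1$. This partitions the nodes of dimension $j$ into trees, each containing one root.

\begin{claim}\label{cl:types}
Every root $e$ satisfies at least one of the following, where the first coordinate of $R_c$ corresponds to a flag of $e$.
\begin{enumerate}
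\item[(0)] Either $e\in N$, or some corner $c$ joins $e$ to a node of larger dimension and $R_c$ projects onto $F_e$.
\item[(1)] $(a,0)\in R_c$ for some corner $c$ at $e$ and some $a\ne0$.
\item[(2)] $(a,0)\in R_c^\perp$ for some corner $c$ at $e$ and some $a\ne0$.
\end{enumerate}
\end{claim}
\begin{proof}
Suppose that all three fail, and let $c$ be a non-invertible corner joining $e$ to a node $e'$. Since (2) fails, $R_c$ projects onto $F_e$. Since (1) fails, it projects injectively into $F_{e'}$. Since (0) fails, $j\le\dim R_c\le\dim F_{e'}\le j$. Both projections are therefore bijective, a contradiction.
\end{proof}

Give each tree a type $0$, $1$ or $2$ satisfied by its root. In a tree of type $1$, carry the vector $a$ from the root along the isomorphisms of the tree. This gives a non-zero $a_e\in F_e$ at each of its nodes. Let $K_e$ be the span of $a_e$ for these nodes, and put $K_e=0$ for all others. We say that a chain has \emph{values in $K$} on a set of corners if its value on each of their flags lies in the corresponding $K_e$.

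The \emph{tail} $\tau_e$ is the chain with values $(a_{e'},a_{e''})$ on the corners $e'e''$ of the tree path from $e$ to the root, and $(a,0)$ on the corner given by (1). It has values in $K$ and size $w(e)+1$, and its boundary is $a_e$ at $e$ and zero elsewhere. In the same way, the trees of type $2$ give subspaces $K'_e\subseteq F_e^*$ and tails in $R^*$.

We would like to factor out $K$. Lifting a closed chain back may then require a tail at each of its nodes, which is too expensive. The next claim shows that most of these tails cancel.

\begin{claim}\label{cl:tails}
Let $\Sigma$ be a connected subgraph of $\Gamma$ with at most $\mu$ corners. Every closed chain of $R$ with values in $K$ outside $\Sigma$ is trivial. The same holds for $R^*$ and $K'$.
\end{claim}
\begin{proof}
By symmetry it suffices to consider a chain $r$ of $R$. For each corner $c$ outside $\Sigma$, the restriction of $r$ to $c$ becomes closed after adding at most two tails. The result has size at most $2\mu+3<D(R)$, so it is trivial. Modulo trivial chains, we may thus write $r$ as
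\[
r'+\sum_{e\in T}\tau_e,
\]
with $r'$ supported on $\Sigma$. As this chain is closed, $T$ consists of nodes of $\Sigma$. Choose such an expression with $|T|$ minimum.

We show that for each $e\in T$, at most $\kappa$ nodes of $T$ lie within distance $w(e)$ of $e$ in $\Sigma$. Suppose that $e_0,\dots,e_\kappa$ are distinct such nodes. By~\eqref{eq:free} we can carry each $a_{e_i}$ to $F_e$ along a path in $\Sigma$. The resulting $\kappa+1$ vectors are linearly dependent. So for some non-empty set $I$, the tails $\tau_{e_i}$ with $i\in I$ form a closed chain together with a chain on $\Sigma$. Its size is at most $\mu+(\kappa+1)(\mu+1)\le 5\kappa\mu$, so it is trivial. Adding it makes $T$ smaller, a contradiction.

For $e\in T$, let $B_e$ be the ball of radius $w(e)/2$ around $e$ in $\Sigma$. No node lies in more than $\kappa$ of these balls, as one sees by considering the one with $w(e)$ largest. In particular, at most $\kappa$ balls contain all nodes of $\Sigma$. Each other ball $B_e$ has at least $(w(e)+1)/2$ nodes, and $\Sigma$ has at most $\mu+1$ nodes. Our expression therefore has size at most
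\[
\mu+\sum_{e\in T}(w(e)+1)\le\mu+\kappa(\mu+1)+2\kappa(\mu+1)\le7\kappa\mu<D(R),
\]
and it is trivial.
\end{proof}

Given a system $S$ and a subspace $L_e$ at each node, the quotient $S/L$ consists of the quotient spaces and the images of the relations. Its dual has spaces $L_e^\perp$, and the chains of $(S/L)^*$ are the chains of $S^*$ with values in these spaces.

\begin{claim}\label{cl:quot}
Let $S$ be a system on $M$ or $M^*$. Suppose that each vector of $\bigoplus_eL_e$ is the boundary of a chain with values in $L$, and that the conclusion of Claim~\ref{cl:tails} holds for $S$ and $L$. Then $k(S/L)=k(S)$, and all closed chains of $S/L$ of size at most $\mu$ are trivial. Moreover, a closed chain of $(S/L)^*$ is trivial if and only if it is trivial in $S^*$.
\end{claim}
\begin{proof}
By the first assumption, every closed chain of $S/L$ lifts to a closed chain of $S$. By the second, every such lift is trivial if the chain is supported on a connected subgraph with at most $\mu$ corners. This applies to the zero chain and to rings. Since rings project to rings, projection is an isomorphism on closed chains modulo trivial ones. A closed chain of size at most $\mu$ is the sum of its restrictions to the components of its support, which are closed, so it is trivial. The last statement follows from Lemma~\ref{lem:dual}(b), because the fluxes of $S/L$ are exactly the projections of the fluxes of $S$.
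\end{proof}

Apply Claim~\ref{cl:quot} to $R$ and $K$, and put $R_1=R/K$. The tails of type $2$ vanish on nodes of type $1$, so they are chains of $R_1^*$. The conclusion of Claim~\ref{cl:tails} passes from $R^*$ to $R_1^*$ by the last statement of Claim~\ref{cl:quot}. We may therefore apply Claim~\ref{cl:quot} again, to $R_1^*$ and $K'$. Put $R_2=(R_1^*/K')^*$. Then $k(R_2)=k(R)$, and closed chains of $R_2^*$ of size at most $\mu$ are trivial. Closed chains of $R_2$ of size at most $\mu$ are trivial in $R_1$, and hence in $R_2$. Thus $D(R_2)>\mu$.

In $R_2$, the nodes of trees of types $1$ and $2$ have dimension $j-1$. All other nodes, and the relations between them, are unchanged. A node $e$ in a tree of type $0$ has a drain of length at most $\delta(e)$ to $N$ or to a node $e'$ of larger dimension. In the latter case $\delta(e')\le2\delta(e)$, and we append the drain of $e'$. The total length is at most $\delta(e)+(2^{\kappa-j}-1)2\delta(e)=(2^{\kappa-j+1}-1)\delta(e)$. This completes round $j$, and the proof of Lemma~\ref{lem:drain}.
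\end{proof}

An \emph{$N$-string} is a chain whose boundary is the sum of two vectors, each located at a node of $N$.

\begin{obs}\label{obs:strings}
Let $r$ be a closed chain and $N$ a non-empty set of nodes. If every node of positive dimension met by the support of $r$ has a drain to $N$ of length at most $\ell$, then $r$ is a sum of $N$-strings of size at most $2\ell+1$.
\end{obs}

Indeed, if $r$ has value $(x,x')$ on a corner joining $e$ and $e'$, add $\theta_e(x)+\theta_{e'}(x')$ to its restriction to that corner. This gives an $N$-string. Summed over all corners, the added terms cancel, since $r$ is closed and each $\theta_e$ is linear.

\begin{cor}\label{cor:radius}
Let $t\ge1$. If $\Gamma$ has radius at most $t$, the vertices and faces of $M$ have at most $t$ corners, and $k(R)>0$, then $D(R)=O(t)$.
\end{cor}
\begin{proof}
Let $N$ consist of one central node, and put $\ell=2^\kappa(t+1)$ and $m=(\kappa+1)(2\ell+1)$. Suppose that $D(R)>(7\kapp a)^\kappa m$, and let $R'$ be given by Lemma~\ref{lem:drain}. Every closed chain of $R'$ is a sum of $N$-strings of size at most $2\ell+1$. Their boundaries sum to zero in a space of dimension at most $\kappa$. They can therefore be partitioned into groups of at most $\kappa+1$ strings, each group having a closed sum. These sums have size at most $m$ and are trivial, so $k(R)=k(R')=0$, a contradiction.
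\end{proof}

From now on $G$ is an $n$-vertex $(\Delta,\rho)$-tiling, viewed as a map. The next lemma deals with the large color.

\begin{lem}\label{lem:ball}
There is a constant $C_0$ with the following property. Let $t\ge1$, let $W$ be a ball of $G$ of radius at most $5t$ that is left by at most $t$ edges, and let $R$ be a system on $G$ with $D(R)>C_0t$. Then every closed chain whose flux is supported on the edges of $G[W]$ is trivial.
\end{lem}
\begin{proof}
We may assume that $G[W]$ has an edge. Make $G[W]$ into a map by keeping the cyclic order of the remaining edges around each vertex. A new corner then replaces a sequence $c_1,\dots,c_h$ of at most $\Delta$ consecutive corners at a vertex. Give it the composite relation
\[
\{(x_0,x_h):\text{ there are }x_1,\dots,x_{h-1}\text{ with }(x_{i-1},x_i)\in R_{c_i}\text{ for all }i\}.
\]
Call this system $R_W$. The annihilator of a composite is the composite of the annihilators, because restricting to the diagonal and projecting are dual operations.

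Choosing the intermediate values $x_i$ extends each closed chain of $R_W$ or $R_W^*$ to a closed chain of $R$ or $R^*$. The size grows by a factor of at most $\Delta$, and the flux on $G[W]$ is unchanged. For chains of $R_W$, the flux of the extension is zero on all other edges. Extension therefore preserves the pairing of fluxes, and Lemma~\ref{lem:dual}(b) gives $D(R_W)\ge D(R)/\Delta$.

A face of the new map is either a face of $G$, or uses only sides from faces of $G$ that contain an edge leaving $W$. It thus has at most $2\Delta t$ corners. The new medial graph has radius at most $\Delta(5t+1)$. For $C_0$ large, Corollary~\ref{cor:radius} gives $k(R_W)=0$.

A chain $r$ as in the statement has equal values on the two flags at each end of a deleted edge. So it induces a closed chain of $R_W$ with the same flux, and this chain is a sum of rings. These rings extend to closed chains of $R$ of size at most $2\Delta^2t$, which are trivial for $C_0$ large. Hence $r$ has the flux of a trivial chain, and is trivial.
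\end{proof}

The \emph{clusters} of a set $Y$ of edges are its components when two edges are considered adjacent if they lie on a common face. In the following lemma, $Y$ is the small color, and the two alternatives in (ii) are the large color and the third color. The minimization in the proof is an argument of Papasoglu~\cite{Pap}.

\begin{lem}\label{lem:color}
For every integer $t\ge\Delta$ there are a set $Y$ of edges of $G$ and a set $A$ of at most $4\Delta^2n/t^2$ vertices such that
\begin{enumerate}[(i)]
\item each cluster of $Y$ has at most $t$ edges, and
\item each component of $G-Y$ either lies in a ball of radius at most $5t$ that is left by at most $t$ edges, or has all its vertices within distance $14t$ of $A$.
\end{enumerate}
\end{lem}
\begin{proof}
Call a vertex $v$ \emph{thin} if $|B(v,5t)|\le t^2/(4\Delta^2)$. Let $A$ be a maximal set of non-thin vertices at pairwise distance more than $10t$. Their balls of radius $5t$ are disjoint, which gives the bound on $|A|$. If $v$ is thin, then by averaging over the layers around $v$, each of the intervals $[t,2t]$ and $[4t,5t]$ contains an integer $r$ such that at most $t/(4\Delta)$ edges leave $B(v,r)$.

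Let $Y_0$ be a smallest set of edges such that each component of $G-Y_0$ lies in a ball of $G$ of radius $2t$. Call such a component \emph{thin} if all its vertices are thin. Let $Y$ consist of the edges of $Y_0$ with an end in a thin component. A thin component lies in $B(v,4t)$ for any of its vertices $v$. Every other vertex is within distance $4t$ of a non-thin vertex, and hence within distance $14t$ of $A$. This proves (ii).

Let $v$ be a thin end of an edge of $Y$, and choose $r\in[t,2t]$ as above. Removing from $Y_0$ the edges inside $B(v,r)$ and adding those that leave this ball gives another admissible set. By minimality, at most $t/(4\Delta)$ edges of $Y_0$ lie inside $B(v,t)$. If the cluster of our edge had at least $\lfloor t/\Delta\rfloor$ edges, then that many would lie inside $B(v,t)$, because faces have length at most $\Delta$. As $\lfloor t/\Delta\rfloor>t/(4\Delta)$, this proves (i).
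\end{proof}

\begin{thm}\label{thm:system}
If $R$ is a system on $G$ with $k(R)\ge k\ge1$, then $D(R)=O\bigl(\sqrt{n/k}\,\log 2k\bigr)$.
\end{thm}
\begin{proof}
Put $t=\lceil C_1\sqrt{n/k}\rceil$. Since $k\le\kappa\Delta n$, we can choose the constant $C_1$ so that $t\ge\Delta$ and the sets $Y,A$ of Lemma~\ref{lem:color} satisfy $2^\kappa|A|\le k/2$. Put $m=\lceil C_2t\log2k\rceil$ for a sufficiently large constant $C_2$, and suppose for a contradiction that $D(R)>(7\kappa)^\kappa m$.

Let $N_0$ contain one edge at each vertex of $A$. Let $N$ consist of $N_0$ and all nodes at distance more than $m$ from $N_0$ in $\Gamma$. Replace $R$ by the system given by Lemma~\ref{lem:drain}, so that now $D(R)>m$.

\smallskip
\noindent\emph{Step 1: the small color.} Let $r$ be a closed chain. We claim that some sum of rings around faces has the same flux as $r$ on $Y$. Otherwise there is $y\in\bigoplus_{e\in Y}F_e^*$ that is orthogonal to the fluxes of all these rings but not to $\bar r$. Each face meets at most one cluster, so we may assume that $y$ is supported on a single cluster. By Lemma~\ref{lem:dual}(a) for $R^*$, it is the flux of a closed chain of size at most $2\Delta t\le m$. That chain is trivial, contradicting Lemma~\ref{lem:dual}(b). Modulo trivial chains, we may therefore assume that $\bar r$ vanishes on $Y$.

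\smallskip
\noindent\emph{Step 2: the large color.} For each component of $G-Y$, the restriction of $r$ to the corners at its vertices is now closed. For components of the first kind in Lemma~\ref{lem:color}(ii), this restriction is trivial by Lemma~\ref{lem:ball}, and we discard it. If $A$ is empty, this shows that $k(R)=0$, so we may assume that it is not.

The remaining chain meets only nodes within distance $15\Delta t$ of $N_0$ in $\Gamma$. Their drains have length at most $\ell=2^\kappa(15\Delta t+1)$. As $\ell+15\Delta t\le m$, these drains end in $N_0$. By Observation~\ref{obs:strings}, every closed chain is, modulo trivial chains, a sum of $N_0$-strings of size at most $2\ell+1$.

\smallskip
\noindent\emph{Step 3: the third color.} Since $k(R)\ge k$, there are $k$ such strings that are linearly independent modulo trivial chains. Form a multigraph on the pairs $(e,x)$ with $e\in N_0$ and $x\in F_e$, in which each of these strings joins the two vectors making up its boundary. It has $k$ edges and at most $k/2$ vertices. So it has a subgraph of minimum degree at least $3$, and hence a cycle (possibly a loop or a double edge) of length at most $2\log2k$. The strings on this cycle sum to a closed chain, which is non-trivial by independence. Its size is at most $2(2\ell+1)\log2k\le m$, a contradiction.
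\end{proof}

It remains to pass from codes to systems. The spaces used here form a cellular cosheaf, and the quotients in Lemma~\ref{lem:drain} are akin to the reductions of discrete Morse theory for such objects~\cite{CGN}. We need nothing from that theory.

\begin{lem}\label{lem:code}
Consider a $\rho$-local stabilizer code on $G$ with $k\ge1$, whose distance $d$ exceeds a suitable constant. There is a system $R$ on $G$, with $\kappa$ bounded in terms of $\Delta$ and $\rho$, such that $k(R)\ge2k$ and $D(R)=\Omega(d)$.
\end{lem}
\begin{proof}
For each generator $s$, choose a vertex $v_s$ such that $s$ is supported in $B(v_s,\rho)$, and a disc $X_s$ of at most $\Delta$ faces containing $G[B(v_s,2\rho)]$. For a vertex or edge $\alpha$, let $\calG_\alpha$ be the set of generators $s$ with $\alpha$ in $X_s$. Let $U_\alpha$ be the set of qubits within distance $\rho$ of every vertex of $\alpha$. All generators acting on $U_\alpha$ belong to $\calG_\alpha$. Writing $\sigma(P)=([P,s])_{s\in\calG}$, we may thus define
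\[
F_\alpha=\F^{\calG_\alpha}\big/\{\sigma(P):P\text{ is supported on }U_\alpha\}.
\]
The members of $\calG_\alpha$ are independent and act within bounded distance of $\alpha$, so $\dim F_\alpha$ is bounded. We write $\hat s$ for the class of the basis vector of $s$. If $e$ is incident with $v$, inclusion induces a map $F_e\to F_v$. For a corner $c$ between $e$ and $e'$ at $v$, let $R_c$ consist of the pairs with equal images in $F_v$.

Call $x\in\bigoplus_eF_e$ a \emph{flow} if at each vertex $v$ the images of the incident $x_e$ sum to zero in $F_v$. Call $y\in\bigoplus_eF_e^*$ a \emph{coflow} if $\sum_{e\in f}y_e(\hat s)=0$ for every generator $s$ and every face $f$ of $X_s$. Fluxes of $R$ are flows, by the definition of $R_c$. Fluxes of $R^*$ are coflows, because the constant value $\hat s$ defines a ring of $R$ around $f$.

Let $x$ be a flow. Lift each $x_e$ to $\tilde x_e\in\F^{\calG_e}$, and write $\sum_{e\ni v}\tilde x_e=\sigma(P_v)$ with $P_v$ supported on $U_v$. The operator $P=\sum_vP_v$ is logical, since each edge contributes twice to $\sigma(P)$. Choosing zero wherever possible, we can make $P$ act on $O(|\operatorname{supp}x|)$ qubits.

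Let $y$ be a coflow. As $X_s$ is a disc, there is a function $\phi_s$ on its vertices with $y_{uv}(\hat s)=\phi_s(u)+\phi_s(v)$ for each of its edges $uv$. Put $S_v=\sum_{s\in\calG_v}\phi_s(v)s$. If $P'$ is supported on $U_{uv}$, then $[P',S_u+S_v]=y_{uv}(\sigma(P'))=0$. Hence $S_u$ and $S_v$ agree on $U_{uv}$. Balls are connected, so there is an operator $Q$ that agrees with $S_v$ on $U_v$ for every $v$. It is logical, because each generator $s$ is supported on $U_{v_s}$. Taking $\phi_s=0$ whenever $y$ vanishes on $X_s$, we can make $Q$ act on $O(|\operatorname{supp}y|)$ qubits.

For all choices made above, we have
\begin{equation}\label{eq:pair}
\sum_ey_e(x_e)=\sum_v\sum_{s\in\calG_v}\phi_s(v)[P_v,s]=\sum_v[P_v,S_v]=[P,Q].
\end{equation}
So for some constant $\varepsilon>0$, flows supported on fewer than $\varepsilon d$ edges are orthogonal to all coflows, and the same holds with flows and coflows exchanged. Lemma~\ref{lem:dual}(b) gives $D(R)=\Omega(d)$. Rings have bounded size and $d$ is large, so Lemma~\ref{lem:dual}(a) also shows that every flow is a flux of $R$ and every coflow is a flux of $R^*$.

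By~\eqref{eq:pair}, to prove $k(R)\ge2k$ it suffices to show that every logical operator arises both from a flow and from a coflow.

Given a logical operator $P$, let $P_v$ be its restriction to the qubits at $v$. For each $s$, the vertices $v$ with $[P_v,s]=1$ form an even subset of $X_s$. Choose a set of edges of $X_s$ having odd degree exactly at these vertices, and let $\tilde x_e(s)$ indicate whether $e$ is chosen. This defines a flow giving $P$.

Given a logical operator $Q$, use (C1) to find, for each $v$, a sum $S_v=\sum_{s\in\calG_v}\phi_s(v)s$ that agrees with $Q$ on $U_v$. Put $y_{uv}(\hat s)=\phi_s(u)+\phi_s(v)$ for $s\in\calG_{uv}$. This is well defined on $F_{uv}$, since $S_u+S_v$ vanishes on $U_{uv}$. It is a coflow giving $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d$ is at most the constant in Lemma~\ref{lem:code}, both bounds are immediate, as $k\le\rho n$. Otherwise take the system given by that lemma. The first bound follows from Theorem~\ref{thm:system}. The second follows from Corollary~\ref{cor:radius}, since $\Gamma$ has radius at most $\Delta(\operatorname{diam}(G)+1)$.
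\end{proof}

\section{Graphs excluding a minor}\label{sec:minor}

We now prove Theorem~\ref{thm:minor}. A \emph{layering} of a graph is a partition of its vertices into sets $V_i$, $i\in\mathbb Z$, such that each edge lies within a layer or joins consecutive layers. A graph has \emph{layered treewidth} at most $p$ if it has a layering and a tree-decomposition in which each bag has at most $p$ vertices in each layer. Dujmovi\'c, Esperet, Morin, Walczak and Wood~\cite{DEMWW} proved that $J$-minor-free graphs of maximum degree $\Delta$ have layered treewidth bounded in terms of $J$ and $\Delta$.

The connectivity graph of a $\rho$-local code on such a graph also has bounded degree and bounded layered treewidth. To see this, merge the layers in groups of $2\rho$, and replace each bag by the set of qubits within distance $\rho$ of it.

The following well-known fact is proved by repeatedly deleting a deepest bag whose subtree has remaining weight more than $a$.

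\begin{obs}\label{obs:bags}
In a tree-decomposition of a graph with non-negative vertex weights of total $a'>0$, one can delete fewer than $a'/a$ bags so that each remaining component has weight at most $a$.
\end{obs}

The next lemma is a variant of the correctability arguments in~\cite{BK,BGKL}.

\begin{lem}\label{lem:correct}
Let $K$ be a set of qubits such that $K\cup N(K)$ induces a graph of treewidth less than $b$ and $|N(K)|\le2b+2$. If $d>3b+3$, then $K$ is correctable.
\end{lem}
\begin{proof}
We use induction on $|K|$, the empty case being clear. Let $Y$ consist of one vertex of $K$, together with a bag whose removal leaves at most half of $N(K)$ in each component. Every component of $K\setminus Y$ has at most $(b+1)+(b+1)$ neighbors, and so is correctable. By (C2), so is $K\setminus Y$. Now apply (C3) with $T=Y\cup N(K)$.
\end{proof}

We need a coloring with a small and a large color, as in~\cite{EJ}, in which the small color also has low total weight. The recursion is of the kind used by Ding and Oporowski~\cite{DO} for tree-partitions.

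\begin{lem}\label{lem:two}
Let $H$ be a graph of maximum degree at most $\Delta$, with vertex weights $\omega\ge1$ such that $\omega(u)\le2\omega(v)$ whenever $u$ and $v$ are adjacent. Suppose that $H$ has a tree-decomposition with bags of weight at most $b$, and let $M$ be a set of marked vertices. Then the vertices can be colored small and large so that
\begin{enumerate}[(i)]
\item each small component has weight $O(b)$;
\item each large component has $O(b)$ marked vertices and $O(b)$ neighbors, and
\item the small vertices have total weight $O(|M|)$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $a=(8\Delta^2+1)b$. We color gradually, keeping the property that each component $K$ of uncolored vertices has only small neighbors, of total weight at most $2a$. If $|K\cap M|\le b$, we color $K$ large.

Otherwise we split $K$ as follows. Let $K_1$ be the set of vertices of $K$ with a neighbor outside $K$, and put $K_2=K\cap N(K_1)$. Then $\omega(K_1)\le4\Delta a$ and $\omega(K_2)\le8\Delta^2a$. By Observation~\ref{obs:bags}, there is a union $Y$ of at most $8\Delta^2+1$ bags such that each component of $H-Y$ contains weight at most $a$ from $K_2$, and at most half of $K\cap M$. Note that $\omega(Y)\le a$. Color $K_1$ large, and color small the vertices of $K\setminus K_1$ that lie in $K_2\cup Y$. The new uncolored components have all their neighbors among these small vertices, so the property is kept.

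The set $K_1$ separates the new small vertices from the old ones, which gives (i). Each large component is either a set $K$ that was not split or a subset of some $K_1$, which gives (ii). For each $i\ge0$, the split sets with $2^ib<|K\cap M|\le2^{i+1}b$ are pairwise disjoint. There are therefore at most $2|M|/b$ splits, which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Let $G$ be the connectivity graph. It has $O(n)$ vertices, bounded degree, and layered treewidth $p=O(1)$. Put $t=\lfloor\varepsilon d\rfloor$ for a small constant $\varepsilon>0$. We may assume that $t\ge2$. Choose a residue class modulo $t$ such that the union $Z$ of the layers indexed by it has $O(n/t)$ vertices.

Put $H=G-Z$ and $M=N(Z)$, so that $|M|=O(n/t)$. Give a vertex of $H$ the weight $1+2^{1-i}t$, where $i\ge1$ is the distance from the index of its layer to the chosen residue class. Each component of $H$ lies between two consecutive layers of $Z$, and a bag restricted to it has weight at most $5pt$. We may thus apply Lemma~\ref{lem:two} with $b=5pt$.

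Give color $1$ to the large vertices, color $2$ to the small unmarked vertices, and color $3$ to the small marked ones. Marked vertices have weight more than $t$, so by (iii) only $O(n/t^2)$ vertices receive color $3$. The graph $G[Z]$ has treewidth less than $p$. By Observation~\ref{obs:bags}, we can give color $3$ to $O(n/t^2)$ of its vertices so that the rest, which receive color $2$, form components of size at most $t$.

No vertex of color $2$ in $H$ has a neighbor in $Z$, so all components of color $2$ have size $O(t)$. A component of color $1$ has treewidth less than $pt$, and by (ii) it has $O(t)$ neighbors in $G$. For $\varepsilon$ small, Lemma~\ref{lem:correct} and (C2) show that colors $1$ and $2$ are both correctable. By (C4), $k=O(n/t^2)=O(n/d^2)$.
\end{proof}

\section{Conclusion}\label{sec:conc}

Both trade-offs are sharp up to a constant factor. For Theorem~\ref{thm:minor} with $J$ non-planar, take $k$ disjoint planar surface codes of side $d$. For Theorem~\ref{thm:main}, start from a hyperbolic surface code on a tiling by $\Theta(k)$ squares, with distance $\Theta(\log k)$, and subdivide each square into an $L\times L$ grid. The resulting semi-hyperbolic codes~\cite{BVCKT} have $n=\Theta(kL^2)$ and $d=\Theta(L\log k)$.

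The requirement that small balls lie in discs cannot be dropped from Theorem~\ref{thm:main}. Take a code with a bounded-degree connectivity graph and with linear dimension and distance~\cite{PK}. Replace each vertex of this graph by a sphere and each edge by a tube, all tiled with boundedly many faces. The code is local on the resulting surface, and $kd^2=\Theta(n^3)$.

The bound of~\cite{BPT} also holds for codes defined by commuting projectors. Our proof of Theorem~\ref{thm:main} uses the linear structure of stabilizer codes throughout, which leaves the following open.

\begin{quest}
Does Theorem~\ref{thm:main} hold for all commuting projector codes?
\end{quest}

Finally, Lemma~\ref{lem:drain} loses a factor $(7\kappa)^\kappa$, and we know of no example that requires such a loss.

\begin{quest}
Does Theorem~\ref{thm:system} hold with a constant that is polynomial in $\kappa$ and $\Delta$?
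\end{quest}

\end{document}
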